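\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theorema}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbb G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Prescribed singular sets]{Area-minimizing hypersurfaces with prescribed real-analytic singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a real-analytic field of regular minimal cones along a real-analytic submanifold is always the field of transverse tangent cones of a minimal submanifold. For quadratic cones over $S^{p-1}\times S^{q-1}$ with $p,q\geq4$ the resulting hypersurface minimizes area. In particular, every closed real-analytic curve in $\R^9$ is the singular set of an area-minimizing hypersurface.
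\end{abstract}

\maketitle

Bombieri, De Giorgi and Giusti \cite{BDG} proved that the Simons cone in $\R^8$ minimizes area, and Federer \cite{Fed} showed that the singular set of an area-minimizing hypersurface in $\R^n$ has dimension at most $n-8$. Which sets occur has been an open problem since then. Isolated singularities are plentiful \cite{CHS,HS,Sz}. So are larger singular sets, provided that one may choose a smooth ambient metric to fit the hypersurface. In this way Smale \cite{Sm2} obtained spheres and tori, and Simon \cite{Sim} obtained arbitrary closed subsets of a linear subspace. Liu \cite{Liu} has recently verified the minimizing property for Simon's examples; see also \cite{HaSp}.

Much less is known for the Euclidean metric, or for any other given analytic metric. Singular sets of positive dimension can be destroyed by perturbation \cite{MS}, and the older examples known to us come from products, cones or symmetry \cite{Sm1}. The closest result to ours is due to Mazzeo and Parker \cite{MP}. They construct non-product minimal submanifolds of $S^1\times\R^N$ with an edge, by perturbing the product of the circle with a cone whose link satisfies a spectral rigidity condition. They expect such perturbations to be very rare when this condition fails.

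We show here that in the real-analytic category both the singular set and the cones along it can be prescribed. Let $\Gamma$ be a real-analytic submanifold of codimension $N$ in a real-analytic Riemannian manifold $(W,g)$. Let $\Gamma_0$ be a relatively compact open subset of $\Gamma$, for instance $\Gamma$ itself if it is compact, and put
$$U_\delta=\{\exp_y x:\ y\in\Gamma_0,\ x\perp T_y\Gamma,\ |x|<\delta\}.$$
A \emph{regular minimal cone} is the cone $\bC\subset\R^N$, of dimension $m\geq2$, over a closed minimal submanifold $\Sigma$ of the unit sphere. An \emph{analytic field} of such cones along $\Gamma$ is a real-analytic reduction of the bundle of orthonormal normal frames to a closed subgroup $G\subset O(N)$ preserving $\bC$. It places a copy $\bC_y$ of $\bC$ in each normal space.

\begin{theorema}\label{main}
For every analytic field of regular minimal cones along $\Gamma$ there are $\delta>0$ and a relatively closed set $M\subset U_\delta$, containing $\Gamma_0$, such that $M\setminus\Gamma_0$ is a smooth minimal submanifold and the tangent cone of $M$ at each $y\in\Gamma_0$ is $\bC_y\times T_y\Gamma$, with multiplicity one.
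\end{theorema}

\begin{theorema}\label{min}
Suppose that the normal bundle of $\Gamma$ is the direct sum of two subbundles of rank at least $4$. Then, for small $\delta$, $\Gamma_0$ is the singular set of an area-minimizing hypersurface in $U_\delta$. If $W=\R^n$ and $\Gamma$ is compact, then $\Gamma$ is the singular set of a compact hypersurface with smooth boundary which has least mass among all integral currents in $\R^n$ with that boundary.
\end{theorema}

Theorem \ref{main} makes no assumption on the spectrum of the link or on the dimension and curvature of $\Gamma$. Theorem \ref{min} implies that, for $n\leq12$, Federer's bound is the only restriction on a compact real-analytic submanifold of $\R^n$ being a singular set. We do not address Simon's question \cite{Sim} whether singular sets in analytic metrics can have gaps or fractional dimension.

The plan of the proof comes from Bielawski's construction \cite{Bie} of Ricci-flat K\"ahler metrics on canonical bundles. There analytic data are given on the fixed-point set of a circle action, and the equation becomes a singular Cauchy problem in the distance from this set. Following G\'erard and Tahara \cite{GT}, the $k$-th coefficient of the series solution is allowed to blow up at the boundary of a complex neighbourhood, to an order linear in $k$. We do the same with $\Gamma$ in place of the fixed-point set. The new difficulty is that there is no symmetry in the normal directions. The indicial polynomial becomes an operator on $\Sigma$ with unbounded spectrum, and the coefficients can no longer be estimated one at a time. In the appendix we estimate all of them at once.

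\section{Proof of Theorem 1}

Let $l=\dim\Gamma$ and $\bG=O(l)\times G$. Let $P\to\Gamma$ be the principal $\bG$-bundle of pairs consisting of an orthonormal tangent frame and a normal frame from the given reduction. The Levi-Civita connection of $\Gamma$ and the $\mathfrak g$-component of the normal connection define an analytic connection on $P$. Let $V_1,\dots,V_l$ be the horizontal vector fields which project, at $p\in P$, to the tangent frame of $p$.

The map $\Phi(p,x)=\exp(p\cdot x)$ identifies a neighbourhood of $\Gamma$ with the quotient by $\bG$ of a neighbourhood of $P\times\{0\}$ in $P\times\R^N$. Denote the vector fields $\partial_{x_1},\dots,\partial_{x_N},V_1,\dots,V_l$ by $e_A$. The group acts on them by constant matrices, and $\bar e_A=d\Phi(e_A)$ is a frame of $\Phi^*TW$ which is orthonormal at $x=0$. Define analytic functions of $(p,x)$ by $g_{AB}=g(\bar e_A,\bar e_B)$ and $\nabla_{e_A}\bar e_B=\Lambda_{AB}^C\bar e_C$. For a function $f$ on $W$, identified with $f\circ\Phi$, we have
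\begin{equation}\label{hess}
\operatorname{Hess}f(\bar e_A,\bar e_B)=e_Ae_Bf-\Lambda_{AB}^Ce_Cf.
\end{equation}

Let $\nu$ be the normal bundle of $\Sigma$ in the sphere. On a conical neighbourhood of $\bC\setminus\{0\}$ we use the coordinates
$$x=r(\theta+z),\qquad r=e^{-t},\quad\theta\in\Sigma,\quad z\in\nu_\theta,\quad|z|<z_0.$$
We look for $M$ as the zero set of $f=z-u(t,\theta,p)$, where $u(t,\theta,p)\in\nu_\theta$ is small. At a point of this set, choose a $g_{AB}$-orthonormal basis $\xi_i$ of $\{\xi:\xi^Ae_Af=0\}$ and let $\pi^{AB}=\sum_i\xi_i^A\xi_i^B$. Put
\begin{equation}\label{M}
\cM(u)=r^2\pi^{AB}\bigl(e_Ae_Bf-\Lambda_{AB}^Ce_Cf\bigr)\big|_{z=u},
\end{equation}
where $f$ is differentiated in a local frame of $\nu$. Since $\pi^{AB}e_Bf=0$, multiplying $f$ by an invertible matrix function multiplies \eqref{M} by the same matrix. Thus $\cM(u)$ is a well-defined section of $\nu$.

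If $u$ is $\bG$-invariant, the zero set of $f$ descends to a submanifold of $W$. We may then compare $f$ with defining functions pulled back from $W$, and \eqref{hess} gives
\begin{equation}\label{H}
\cM(u)=-r^2H^Ae_Af,
\end{equation}
where $H^A\bar e_A$ is the mean curvature vector. Hence this submanifold is minimal if and only if $\cM(u)=0$.

Fix finitely many vector fields $X_a$ spanning $T\Sigma$, acting on sections of $\nu$ by covariant differentiation. Let $j^2u$ be the list of all $Du$, where $D$ is a word of length at most two in $\partial_t,X_a,V_i$. We write $U=(U_D)$ for the corresponding variables.

\begin{lemma}\label{form}
The equation $\cM(u)=0$ can be written as
\begin{equation}\label{eq}
\bigl((\partial_t-\kappa)^2+J\bigr)u=F(\theta,p,e^{-t},j^2u).
\end{equation}
Here $\kappa\geq0$, the operator $J$ is the sum of $\Delta=-\nabla^*\nabla$ on $\Sigma$ and a symmetric endomorphism of $\nu$, and $F(\theta,p,\eta,U)$ has the following properties:
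\begin{enumerate}
\item[(a)] near $\eta=0$, $U=0$, it extends to a smooth function which is holomorphic in $(p,\eta,U)$;
\item[(b)] $F$ and $\partial F/\partial U$ vanish at $\eta=0$, $U=0$;
\item[(c)] if $D$ has length two, then $\partial F/\partial U_D$ is a scalar multiple of the identity;
\item[(d)] $J$ commutes with $\bG$, and so does $u\mapsto F(\theta,p,\eta,j^2u)$ for each $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector fields $r\partial_{x_i}$ are combinations of $\partial_t$, the $X_a$ and derivatives along the fibres of $\nu$, with coefficients independent of $t$ and analytic in $z$. Moreover $r^2e_Ae_B=(re_A)(re_B)-(e_Ar)re_B$, and $e_Ar$ is independent of $t$. Therefore $\cM(u)=\mathcal F(\theta,p,r,j^2u)$, where $r$ enters only through $g_{AB}$, $r\Lambda_{AB}^C$ and $rV_i$. The function $\mathcal F$ satisfies (a) and is equivariant. It satisfies (c) because the second derivatives of $u$ are contracted with the scalars $\pi^{AB}$.

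At $r=0$ we have $g_{AB}=\delta_{AB}$, and the terms $r\Lambda_{AB}^C$ and $rV_i$ disappear. So $\mathcal F(\theta,p,0,\cdot)$ is the operator \eqref{M} for a graph over $\bC$ in $\R^N$. It vanishes at $u=0$. The Jacobi operator of the cone is
$$J_{\bC}=\partial_r^2+(m-1)r^{-1}\partial_r+r^{-2}(\Delta+\mathcal A),$$
with $\mathcal A$ a symmetric endomorphism of $\nu$. By \eqref{H}, the linearization of $\mathcal F(\theta,p,0,\cdot)$ at $u=0$ is
$$-rJ_{\bC}(ru)=-\bigl(\partial_t^2-m\partial_t+m-1+\Delta+\mathcal A\bigr)u.$$
We take $\kappa=m/2$ and $J=\Delta+\mathcal A+m-1-\kappa^2$, and we let $F$ be $\mathcal F$ minus its linear part in $U$ at $(\eta,U)=(0,0)$.
\end{proof}

Prescribing the cones amounts to the singular initial condition $u=0$ at $r=0$. Theorem \ref{CK} of the appendix provides a $\bG$-invariant $C^3$ solution of \eqref{eq}, defined for large $t$ and for $p$ over a neighbourhood of $\overline\Gamma_0$, with
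\begin{equation}\label{decay}
|Du|\leq Cr^{1/4}\quad\text{for all words $D$ of length at most $3$.}
\end{equation}
Let $M$ be the union of $\Gamma_0$ and the image of $\{z=u\}$ in $U_\delta$. On the graph $|x|=r(1+|u|^2)^{1/2}$, so $M$ is closed in $U_\delta$ for small $\delta$. Away from $\Gamma_0$ it is a $C^3$ minimal submanifold, hence smooth. By \eqref{decay}, its dilations about $y\in\Gamma_0$ converge to $\bC_y\times T_y\Gamma$ with multiplicity one. This proves Theorem \ref{main}.

\section{Proof of Theorem 2}

Let the two subbundles have ranks $p,q\geq4$. Analytic sections of an analytic vector bundle are dense in the smooth ones \cite{Gra}. We approximate the orthogonal projection onto the first subbundle by an analytic field of symmetric endomorphisms, and take its spectral projection. This gives an analytic orthogonal splitting with the same ranks, that is, an analytic field of the cones
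$$\bC=\{\xi=\zeta\}\subset\R^p\times\R^q,\qquad\xi=\frac{|x'|}{\sqrt{p-1}},\quad\zeta=\frac{|x''|}{\sqrt{q-1}},$$
with $G=O(p)\times O(q)$. Let $M$ be the hypersurface constructed in Section 1. Its singular set is exactly $\Gamma_0$.

We prove that $M$ minimizes by the method of subcalibrations of De Philippis and Paolini \cite{DP}. As in \cite{Liu}, a non-integer degree makes the subcalibration strict, so that it survives perturbation. Put
$$f_0=\xi^{7/2}-\zeta^{7/2},\qquad h_0=|x|\Div\bigl(\nabla f_0/|\nabla f_0|\bigr)\quad\text{on }\R^N\setminus\{0\}.$$
The function $h_0$ is continuous, homogeneous of degree zero, and smooth near $\bC$.

\begin{lemma}\label{sub}
The function $h_0$ has the same sign as $f_0$, and its normal derivative along $\bC$ is non-zero.
\end{lemma}

\begin{proof}
By direct computation, $h_0$ is the product of a positive function and
$$\bigl((q-1)\xi^5+(p-1)\zeta^5\bigr)\bigl(\xi^{3/2}-\zeta^{3/2}\bigr)-\tfrac52(\xi\zeta)^{3/2}\bigl(\xi^{7/2}-\zeta^{7/2}\bigr).$$
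The sign is correct when $\xi\zeta=0$. Otherwise, by homogeneity and symmetry, we may take $\xi=e^s$, $\zeta=e^{-s}$ with $s\geq0$. Since $p,q\geq4$, the expression is then at least
$$12\cosh5s\,\sinh\tfrac32s-5\sinh\tfrac72s=6\sinh\tfrac{13}2s-11\sinh\tfrac72s\geq\tfrac17\sinh\tfrac72s,$$
where we used $\sinh\frac{13}2s\geq\frac{13}7\sinh\frac72s$.
\end{proof}

\begin{proposition}\label{perim}
For small $\delta$, $M$ is the boundary in $U_\delta$ of a set which minimizes perimeter under compactly supported changes.
\end{proposition}

\begin{proof}
The bundle $\nu$ has a $G$-invariant unit section, so we treat $z$ and $u$ as real numbers. We choose the section and $z_0$ so that $f_0$ has the sign of $z$. Let $\chi(z)$ be a cut-off function supported in $|z|<z_0$ and equal to $1$ near $0$. Let $f$ be the composition of $f_0$ with the map $z\mapsto z-\chi(z)u(t,\theta,p)$, extended by the identity. It descends to $U_\delta\setminus\Gamma_0$, and its zero set is $M\setminus\Gamma_0$. Put
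$$\mathbf n=\nabla f/|\nabla f|,\qquad h=|x|\Div\mathbf n,$$
using the metric $g$. We have $V_if_0=0$ and $g_{AB}=\delta_{AB}+O(|x|)$. So \eqref{hess} and \eqref{decay} give $h-h_0=O(|x|^{1/4})$, and also $\partial_z(h-h_0)=O(|x|^{1/4})$ for small $|z|$.

By Lemma \ref{sub} there is $z_1>0$ such that $\partial_zh>0$ for $|z|\leq z_1$, if $\delta$ is small. As $M$ is minimal, $h=0$ at $z=u$. Thus $h$ has the sign of $f$ for $|z|\leq z_1$. Elsewhere $|h_0|$ is bounded below, and the same conclusion holds for small $\delta$.

Let $\Omega=\{f<0\}$, and let $\Omega'$ be a set of finite perimeter which agrees with $\Omega$ outside a compact subset of $U_\delta$. The field $\mathbf n$ has unit length and is the outward normal of $\Omega$ along $M$. The divergence theorem gives
$$\operatorname{Per}(\Omega')-\operatorname{Per}(\Omega)\geq\int(1_{\Omega'}-1_\Omega)\Div\mathbf n\geq0.$$
To justify it near $\Gamma_0$, multiply $\mathbf n$ by a function cutting off at distance $\eps$ from $\Gamma_0$. The errors tend to zero with $\eps$, because $\Div\mathbf n=O(1/|x|)$ and $\Gamma_0$ has codimension at least $8$.
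\end{proof}

Now let $W=\R^n$ and let $\Gamma=\Gamma_0$ be compact. Fix $\delta$ as in the proposition. For small $\eps$, the set $M_\eps=M\cap\overline U_\eps$ is an integral current with smooth boundary, and its mass tends to zero with $\eps$. Let $S$ have least mass among integral currents with the same boundary. Suppose that $\eps<\delta/4$ and that the support of $S$ contains a point outside $U_{\delta/2}$. Then the monotonicity formula bounds the mass of $S$ below by a constant times $\delta^{n-1}$, which is impossible for small $\eps$.

Hence $S-M_\eps$ is a cycle in $U_{\delta/2}$. It is the boundary of an integer-valued $BV$ function $\phi$ with compact support. The complement of $\overline U_{\delta/2}$ is connected, so $\phi$ vanishes there. Apply Proposition \ref{perim} to $\Omega'=\{1_\Omega+\phi\geq1\}$. By the coarea formula,
$$\mathbf M(M)\leq\operatorname{Per}(\Omega')\leq\mathbf M(M-M_\eps+S)\leq\mathbf M(M)-\mathbf M(M_\eps)+\mathbf M(S).$$
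Thus $M_\eps$ has least mass, and Theorem \ref{min} is proved. The components of $\Gamma$ may have different dimensions, since $M$ is constructed near each of them separately.

\section{Examples}

The hypothesis of Theorem \ref{min} holds automatically when the codimension is large enough.

\begin{proposition}
A compact real-analytic submanifold of $\R^n$ of dimension $l$ is the singular set of an area-minimizing hypersurface whenever $n-l\geq\max(8,l+4)$. For $n\leq12$ it is such a singular set if and only if $l\leq n-8$.
\end{proposition}

\begin{proof}
A vector bundle of rank at least $l+4$ over an $l$-manifold has a trivial subbundle of rank $4$. Here its complement has rank at least $4$. If $n\leq12$ and $l\leq n-8$, then $l+4\leq8\leq n-l$. The converse is Federer's theorem.
\end{proof}

This covers all closed analytic curves in $\R^9$, the lowest dimension in which singular curves can occur, and all closed analytic surfaces in $\R^{10}$, orientable or not. By Whitney's embedding theorem, every closed manifold is diffeomorphic to a singular set. In general, a compact analytic submanifold of $\R^n$ satisfies the hypothesis of Theorem \ref{min} in $\R^{n+8}$. There is also no local obstruction: every germ of an analytic submanifold of codimension at least $8$, in any analytic Riemannian manifold, is the germ of a singular set.

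The next examples concern the cones rather than the singular set. Let $\Gamma$ be a straight line in $\R^9$, let $\bC$ be the Simons cone, and let $\rho:\Gamma\to SO(8)$ be any analytic map. By Theorem \ref{main} and Proposition \ref{perim}, each bounded open interval of $\Gamma$ is the singular set of a minimizing hypersurface with tangent cones $\rho(y)\bC\times\R$. Similarly, in the setting of \cite{MP}, take any analytic graph over the circle in $S^1\times\R^N$, any analytic orthonormal normal frame along it, and any regular minimal cone. Theorem \ref{main} gives a minimal submanifold with this edge and these cones, whether or not the link is spectrally rigid.

\appendix
\section{A Cauchy-Kovalevskaya theorem for equations with a conical singularity}

In this appendix $\Sigma$ is any closed Riemannian manifold, $\nu$ is a vector bundle over it with a metric connection, and the $V_i$ are any analytic vector fields on an analytic manifold $P$. A compact Lie group $\bG$ acts analytically on $P$, and acts on $(\Sigma,\nu)$ preserving the metrics and the connection.

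\begin{theorem}\label{CK}
Let $\kappa$, $J$ and $F$ be as in the statement of Lemma \ref{form}, and let $Q\subset P$ be compact. Then \eqref{eq} has a $\bG$-invariant $C^3$ solution, defined for large $t$ and for $p$ near $Q$, whose derivatives of order at most $3$ are $O(e^{-t/4})$.
\end{theorem}

We shall expand the solution in an auxiliary variable $\sigma$, which is roughly a power of $r$. The linearized equation is solved by duality, using two classical tools. The first is a Carleman estimate with a convexified weight, in the manner of \cite[\S17.2]{Ho2}. The second is the $L^2$ estimate of H\"ormander \cite{Ho1}, in the following form \cite{Dem}.

\medskip\noindent($*$) \emph{Let $(Y,\omega)$ be a Stein K\"ahler manifold, and let $\Psi$ be a smooth function with $i\partial\bar\partial\Psi+\operatorname{Ric}(\omega)\geq\alpha\omega$, where $\alpha>0$. Then every smooth $h\in L^2(e^{-\Psi})$ lies within distance $C\alpha^{-1/2}\|\bar\partial h\|$ of a holomorphic function, both norms being those of $L^2(e^{-\Psi})$.}
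\medskip

The nonlinear equation is then solved by Newton's method with a shrinking radius of convergence, as in \cite{Nir}.

We may assume that $Q$ is invariant. Complexify a relatively compact invariant neighbourhood of $Q$, so that $F$ and the $V_i$ extend holomorphically and the group $\bG'$ generated by $\bG$ and complex conjugation acts. Conjugation acts on functions by $h\mapsto\overline{h(\bar y)}$. Let $\psi_0$ be the squared distance from $P$ in an invariant Hermitian metric; it is strictly plurisubharmonic near $P$. Let $\psi_1\geq0$ be an invariant smooth function which vanishes on $Q$ and exceeds $1$ outside a compact set. For a small $\eps_1>0$ put
$$d=\eps_1(1-\psi_1)-\psi_0,\qquad Y=\{d>0\},\qquad\omega=-i\partial\bar\partial d.$$
Then $Y$ is a relatively compact neighbourhood of $Q$, $d\leq1$ on $Y$, and $\omega$ is a K\"ahler form near $\overline Y$. Since $i\partial\bar\partial(-\log d)\geq\omega$, the manifold $Y$ is Stein. We integrate over $Y$ with the volume form $dy$ of $\omega$, and set
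$$n_0=\dim P,\qquad B=n_0+3,\qquad A=2B+1.$$

For a small constant $c$ and $k\geq1$, the coordinate ball of radius $c\,d(y)/k$ about $y$ lies in $Y$. On this ball $d^\alpha$ varies by a bounded factor if $|\alpha|\leq Ak$. Cauchy's estimates and the mean value inequality therefore give, for $i\leq3$ and holomorphic $h$ with values in a Hilbert space,
\begin{equation}\label{cauchy}
\begin{gathered}
\sup d^{\alpha+i}|\nabla^ih|\leq Ck^i\sup d^\alpha|h|,\qquad\|d^{\alpha+i}\nabla^ih\|_{L^2}\leq Ck^i\|d^\alpha h\|_{L^2},\\
\sup d^{\alpha+n_0}|h|\leq Ck^{n_0}\|d^\alpha h\|_{L^2}.
\end{gathered}
\end{equation}

Let $H^s$ be the Sobolev space on $\R\times\Sigma$, with a fixed integer $s$ so large that its norm controls the $C^5$ norm. By a \emph{series} we mean $f=\sum_{k\geq1}f_k\sigma^k$, where $f_k:Y\to H^s$ is holomorphic. Its values may be scalars, or sections of the complexification of $\nu$ or $\operatorname{End}\nu$. For $\frac12\leq R\leq1$ put
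$$\|f\|_{R,c}=\sum_{k\geq1}k^{10}R^k\sup_Yd^{Ak-c}\|f_k\|_{H^s}.$$
This norm increases with $R$ and $c$, and
\begin{equation}\label{alg}
\|ff'\|_{R,c+c'}\leq C\|f\|_{R,c}\|f'\|_{R,c'}.
\end{equation}
Let $K=\sigma\partial_\sigma$. From now on a \emph{word} is a word of length at most two in $K,\partial_t,X_a,V_i$. It is \emph{transverse} if it contains no $V_i$. We write $|w|_R=\sum_D\|Dw\|_{R,B}$, the sum being over all words.

Define $\varphi(t)$ and $\mu(t)>0$ by
$$\varphi(0)=0,\qquad\varphi'=\frac14-\frac1{16}\arctan\frac t4,\qquad\mu^2=-\varphi''=\frac1{4(16+t^2)}.$$
Then $\frac18<\varphi'<\frac38$, every derivative of $\mu$ is $O(\mu)$, and $|(\mu^2)''|\leq\mu^2/8$. The model operator is
$$L_0=(\partial_t-a)^2+J,\qquad a=\varphi'K+\kappa+\tfrac14.$$

\begin{proposition}\label{lin}
There are positive constants $\eps_0,\rho,C$ with the following property. Let $\frac12\leq R'<R\leq1$. Let $E=\sum_Dc_DD$, where the $c_D$ are series with $\sum_D\|c_D\|_{R,3}\leq\eps_0$, and $c_D$ is scalar when $D$ has length two. Then for every series $f$ with $\|f\|_{R,2B}<\infty$ there is a series $w$ such that
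\begin{equation}\label{lineq}
(L_0-\mu^2E)w=\mu^2f,\qquad|w|_{R'}\leq C(R-R')^{-\rho}\|f\|_{R,2B}.
\end{equation}
If $E$ and $f$ are $\bG'$-invariant, then $w$ can be taken $\bG'$-invariant.
\end{proposition}

We prepare the proof with two lemmas. After rescaling $\sigma$, we may assume that $R=1$. Write $c_D=\sum_jc_{D,j}\sigma^j$ and
$$\gamma_j=\max_D\sup_Yd^{Aj-3}\|c_{D,j}\|_{H^s},\qquad\text{so that}\quad\sum_jj^{10}\gamma_j\leq\eps_0.$$
Let $\alpha_k=Ak-2B\geq k$, and let $\cB_k$ be the space of holomorphic functions in $L^2(Y,d^{2\alpha_k}dy)$. We identify
$$\sum_{k\geq1}v_k\sigma^k\quad\text{with the function}\quad\sum_{k\geq1}v_kd^{\alpha_k}e^{ik\tau}\quad\text{on }\R\times\Sigma\times Y\times S^1,$$
so that $K=-i\partial_\tau$. Unlabelled norms, inner products and adjoints refer to $L^2$ of this product. Let $\cH$ be the closed subspace of functions of the above form with $v_k\in L^2(\R\times\Sigma;\nu\otimes\cB_k)$, and let $\Pi$ be the orthogonal projection onto $\cH$. A \emph{test series} is a finite sum with $v_k\in C_c^\infty(\R\times\Sigma;\nu\otimes\cB_k)$.

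The first lemma trades the derivatives $V_i$ for $K$.

\begin{lemma}\label{toep}
On test series $E=\Pi\tilde E$, where
$$\tilde E=\sum_{j\geq1}\ \sum_{D\ \mathrm{transverse}}b_{jD}(t,\theta,y)e^{ij\tau}D.$$
The coefficient $b_{jD}$ is scalar if $D$ has length two, and the numbers
$$\beta_j=\max_D\sup_Y\bigl(d^{-1}\|b_{jD}\|_{H^s}+\|\nabla_yb_{jD}\|_{H^s}\bigr)$$
satisfy $\sum_jj^7\beta_j\leq C\eps_0$.
\end{lemma}

\begin{proof}
A term of $E$ has the form $c\,\sigma^j\mathcal VD'$, where $D'$ is transverse, $\mathcal V$ is a product of $e\leq2$ of the $V_i$, and $\|c\|_{H^s}\leq\gamma_jd^{3-Aj}$. By \eqref{cauchy}, $c\mathcal V$ is bounded from $\cB_k$ to $\cB_{k+j}$. Let $h\in\nu_\theta\otimes\cB_k$, $h'\in\nu_\theta\otimes\cB_{k+j}$ and $\alpha=\alpha_{k+j}$. The holomorphic vector fields $V_i$ annihilate $\overline{h'}$. Integrating by parts, we get
$$\int_Y\langle c\mathcal Vh,h'\rangle d^{2\alpha}dy=\int_Y\bigl\langle\mathcal V^{t}(cd^{2\alpha})h,h'\bigr\rangle dy,$$
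where $\mathcal V^t$ is the transpose with respect to $dy$. There are no boundary terms: if we cut off at $d=\eps$, the extra terms are bounded by a constant times the integral of $|h||h'|d^{\alpha_k+\alpha+1}$ over $\{d<2\eps\}$.

Thus, on the $k$-th coefficient, $c\,\sigma^j\mathcal V$ acts as multiplication by
$$d^{Aj-2\alpha}\mathcal V^t(cd^{2\alpha})e^{ij\tau},$$
followed by $\Pi$. Since $\alpha=Ak+Aj-2B$, this multiplier is a polynomial of degree at most $e$ in $k$. By \eqref{cauchy}, its coefficients $be^{ij\tau}$ satisfy $\|b\|_{H^s}\leq Cj^2\gamma_jd$ and $\|\nabla_yb\|_{H^s}\leq Cj^3\gamma_j$. It remains to replace $k$ by $K$. Words of length two arise only from words of length two, so their coefficients are scalar.
\end{proof}

Put $S=\mu^2\tilde E$ and $\tilde L=L_0-S$. These are differential operators on $\R\times\Sigma\times S^1$, with $y$ as a parameter. The formal adjoint of $L=L_0-\mu^2E$ in $\cH$ is $L^*=\Pi\tilde L^*$.

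\begin{lemma}\label{carl}
If $\eps_0$ is small, then $\|\mu K^{3/2}v\|\leq C\|L^*v\|$ for all test series $v$.
\end{lemma}

\begin{proof}
Let $[v]^2=\sum\|\mu K^{-1/2}Dv\|^2$, summed over transverse words. We prove four inequalities.

\emph{Step 1: the model operator.} On the $k$-th coefficient, $a$ is a function of $t$ with $a'=-k\mu^2$ and $a\geq\max(\frac14,\frac k8)$. The symmetric part of $(\partial_t-a)^2$ is $\partial_t^2+a^2$ and its antisymmetric part is $-2a\partial_t-a'$. The operator $J$ is symmetric and commutes with both. Integration by parts gives, for $v$ of degree $k$,
$$\|L_0^*v\|^2-\|L_0v\|^2=\int-8a'\bigl(|\partial_tv|^2+a^2|v|^2\bigr)+2a'''|v|^2.$$
Here $2|a'''|\leq k\mu^2/4\leq4k\mu^2a^2$. Summing over $k$, we obtain
\begin{equation}\label{s1}
\|L_0^*v\|^2-\|L_0v\|^2\geq\tfrac1{16}\|\mu K^{3/2}v\|^2.
\end{equation}

\emph{Step 2: the perturbation.} We have $\|\tilde L^*v\|^2-\|\tilde Lv\|^2=\langle[\tilde L,\tilde L^*]v,v\rangle$. This differs from the left side of \eqref{s1} by a sum of terms $\pm\langle[T,T'^*]v,v\rangle$. Here $T$ and $T'$ are either $L_0$ or terms of $S$, and at least one of them comes from $S$. Their second-order parts are scalar, so $[T,T'^*]$ has order at most three. After one integration by parts, each such expression is a sum of boundedly many terms
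$$\langle\mu^2ce^{ij\tau}Dv,D_1v\rangle,\qquad j\in\mathbb Z,$$
where $D,D_1$ are transverse, $D_1$ has length at most one, and $c=c(t,\theta,y)$.

At most five derivatives fall on the coefficients. If one factor comes from $S$, with index $j_1$, then $|j|=j_1$ and $|c|\leq Cj_1^5\beta_{j_1}$. If both do, then $|j|=|j_1-j_2|$ and $|c|\leq C(j_1j_2)^5\beta_{j_1}\beta_{j_2}$. The term pairs degree $k$ with degree $k+j$, and $k\leq(1+|j|)(k+j)$ when both are positive. So it is bounded by
$$(1+|j|)^{1/2}\sup|c|\,\|\mu K^{-1/2}Dv\|\,\|\mu K^{1/2}D_1v\|\leq(1+|j|)^{1/2}\sup|c|\,[v]^2.$$
Summing and using \eqref{s1}, we find
\begin{equation}\label{s2}
\|\tilde L^*v\|^2\geq\tfrac1{16}\|\mu K^{3/2}v\|^2-C\eps_0[v]^2.
\end{equation}

\emph{Step 3: the projection.} We can write
$$S^*v=\sum_{j,D}\mu^2b'_{jD}e^{-ij\tau}Dv,\qquad d^{-1}|b'_{jD}|+|\nabla_yb'_{jD}|\leq Cj^2\beta_j,$$
with $D$ transverse, so that $Dv\in\cH$. Fix $(t,\theta)$ and a coefficient $b'=b'_{jD}$, and let $h\in\nu_\theta\otimes\cB_k$. Then
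$$b'e^{-ij\tau}\cdot hd^{\alpha_k}e^{ik\tau}=(b'd^{Aj}h)\,d^{\alpha_{k-j}}e^{i(k-j)\tau}.$$
The Ricci form of $\omega$ is bounded on $Y$. Hence there is $k_0$ such that, for $k\geq2j+k_0$, the estimate ($*$) applies with $e^{-\Psi}=d^{2\alpha_{k-j}}$ and $\alpha=k/2$. Since $|\bar\partial(b'd^{Aj}h)|\leq Cj^3\beta_jd^{Aj}|h|$, the part of this function removed by $\Pi$ has norm at most
$$Cj^3\beta_jk^{-1/2}\|h\|_{\cB_k}.$$
For $k<2j+k_0$ the whole function satisfies this bound. For fixed $j$, different values of $k$ give orthogonal functions. Therefore
\begin{equation}\label{s3}
\|(1-\Pi)S^*v\|\leq C\eps_0[v].
\end{equation}

\emph{Step 4: ellipticity.} In degree $k$ we have $L_0^*=\partial_t^2+\Delta+O(k)\partial_t+O(k^2)$. The $H^2$ estimate for $\partial_t^2+\Delta$, applied to $\mu v_k$, and interpolation give
$$[v]\leq C\bigl(\|\mu K^{-1/2}L_0^*v\|+\|\mu K^{3/2}v\|\bigr).$$
Now $L_0^*v=L^*v+\Pi S^*v$. Since $k\leq(1+j)(k-j)$ for $k>j$, we have $\|\mu K^{-1/2}\Pi S^*v\|\leq C\eps_0[v]$. Thus, for small $\eps_0$,
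\begin{equation}\label{s4}
[v]\leq C\bigl(\|L^*v\|+\|\mu K^{3/2}v\|\bigr).
\end{equation}

Finally, $L_0^*v\in\cH$, so \eqref{s2} and \eqref{s3} give
$$\|L^*v\|^2=\|\tilde L^*v\|^2-\|(1-\Pi)S^*v\|^2\geq\tfrac1{16}\|\mu K^{3/2}v\|^2-C\eps_0[v]^2.$$
By \eqref{s4}, the last term can be absorbed if $\eps_0$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
Normalize $f$ by $\|f\|_{1,2B}=1$. Then $f\in\cH$ and $\|f\|\leq C$. By Lemma \ref{carl}, $|\langle\mu^2f,v\rangle|\leq C\|L^*v\|$ for all test series. By the Hahn--Banach theorem there is $w\in\cH$ with $\|w\|\leq C$ and $\langle w,L^*v\rangle=\langle\mu^2f,v\rangle$ for all such $v$. This says that each coefficient of the equation $Lw=\mu^2f$ holds as a $\cB_k$-valued distribution on $\R\times\Sigma$. We take the solution of least norm. It is unique, and so it is invariant when $E$ and $f$ are.

Evaluation at $y\in Y$ is continuous on $\cB_k$. Hence, for each $y$,
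\begin{equation}\label{rec}
L_0w_k=\mu^2f_k+\mu^2\sum_{j<k}\sum_Dc_{D,j}Dw_{k-j}.
\end{equation}
By induction on $k$ and elliptic regularity, $w_k$ takes values in $H^{s+2}$. The estimates below show that it is locally bounded there, so it is holomorphic as an $H^{s+2}$-valued function.

Since $\alpha_k+n_0=Ak-B-3$, the last inequality in \eqref{cauchy} gives
$$\sup_Yd^{Ak-B-3}\|w_k\|_{L^2(\R\times\Sigma)}\leq Ck^{n_0}.$$
The elliptic estimate for $\partial_t^2+\Delta$ and interpolation give
$$\sum_{i=0}^2k^{2-i}\|w_k\|_{H^{s+i}}\leq C\bigl(\|L_0w_k\|_{H^s}+k^{s+2}\|w_k\|_{L^2}\bigr).$$
Let $M_k$ be the supremum over $Y$ of $d^{Ak-B-3}$ times the left side. In \eqref{rec}, each $V_i$ costs a factor $C(k-j)/d$ by \eqref{cauchy}. The factor $d^3$ in the bound for $c_{D,j}$ compensates for the powers of $d$. Therefore
$$M_k\leq Ck^{s+2+n_0}+C\sum_{j<k}\gamma_jM_{k-j}.$$
If $C\eps_0\leq\frac12$, induction yields $M_k\leq2Ck^{s+2+n_0}$. Using \eqref{cauchy} once more,
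$$|w|_{R'}\leq C\sum_kk^{10}R'^kM_k\leq C(1-R')^{-\rho},\qquad\rho=s+n_0+13.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{CK}]
Replacing $e^{-t}$ by $\lambda e^{-t}$ in \eqref{eq}, with $\lambda>0$, amounts to a translation in $t$. We make this change and substitute
\begin{equation}\label{subst}
u=e^{-t/4}w(t,\theta,y,\sigma),\qquad\sigma=\lambda e^{-\varphi(t)}.
\end{equation}
Then $\partial_t$ acts on $w$ as $\partial_t-\varphi'K-\frac14$, and $\lambda e^{-t}=e^{\varphi-t}\sigma$. Let $\tilde\jmath^{\,2}w$ be the list $j^2w$ with $\partial_t$ replaced by this operator. Let $\chi$ be a fixed smooth function, equal to $0$ for $t\leq0$ and to $1$ for $t\geq1$. For a large $T$ we shall solve
\begin{equation}\label{nl}
L_0w=\mu^2\cN(w),\qquad\cN(w)=\chi(t-T)\mu^{-2}e^{t/4}F\bigl(\theta,y,e^{\varphi-t}\sigma,e^{-t/4}\tilde\jmath^{\,2}w\bigr).
\end{equation}

By (a) and (b), the Taylor series of $F$ consists of terms $\eta^iF_{ih}(U,\dots,U)$. Here $F_{ih}$ is $h$-linear, $2i+h\geq2$, and $\|F_{ih}\|_{C^s(\Sigma)}\leq C^{i+h}$ uniformly on $Y$. In $\cN$ such a term acquires the factor
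$$\chi(t-T)\mu^{-2}e^{t/4}e^{i(\varphi-t)}e^{-ht/4}.$$
We have $\varphi\leq t/2$ for $t\geq0$, and $2i+h-1\geq(i+h)/2$. So this factor and its first $s$ derivatives are bounded by $C^{i+h}\mu^{-2}e^{-(i+h)t/8}$, and they vanish for $t\leq T$. Given $\eps>0$, we can therefore choose $T$ so that
$$\cN(w)=\sum_{2i+h\geq2}\sigma^i\cN_{ih}(\mathbf w,\dots,\mathbf w),\qquad\sup_Y\|\cN_{ih}\|_{H^s}\leq\eps^{i+h},$$
where $\mathbf w$ is the list of all $Dw$.

Let $\eps$ be small and $|w|_R,|w'|_R\leq1$. Write the linearization as $\cN'(w)=\sum_Dc_DD$. Each term of $c_D$ contains a factor $\sigma$ or a factor $Dw$. Since $A>2B$ and $B\geq3$, \eqref{alg} gives
\begin{equation}\label{est}
\begin{gathered}
\|\cN(0)\|_{1,2B}\leq C\eps,\qquad\sum_D\|c_D\|_{R,3}\leq C\eps\leq\eps_0,\\
\|\cN(w+w')-\cN(w)-\cN'(w)w'\|_{R,2B}\leq C|w'|_R^2.
\end{gathered}
\end{equation}
By (c), $c_D$ is scalar for words of length two. By (d) and the reality of $F$, the operators $L_0$ and $\cN$ commute with $\bG'$.

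Put $R_j=\frac12+2^{-j-1}$ and $w^0=0$. Suppose that $w^j$ is invariant and $|w^j|_{R_j}\leq1$, and set
$$f^j=\cN(w^j)-\mu^{-2}L_0w^j,\qquad\delta_j=\|f^j\|_{R_j,2B}.$$
Proposition \ref{lin}, with $E=\cN'(w^j)$ and $f=f^j$, provides an invariant correction $w^{j+1}-w^j$ with
$$|w^{j+1}-w^j|_{R_{j+1}}\leq C2^{\rho j}\delta_j.$$
The new error $f^{j+1}$ is the quadratic remainder in \eqref{est}, so $\delta_{j+1}\leq C_14^{\rho j}\delta_j^2$. Hence each of the numbers $C_14^{\rho(j+1)}\delta_j$ is at most the square of the preceding one. Since $\delta_0\leq C\eps$, for small $\eps$ the norms of the corrections have sum at most $1$, and the induction continues indefinitely. The limit is an invariant solution of \eqref{nl} with $|w|_{1/2}\leq1$.

Choose $d_0>0$ such that $Q\subset\{d>d_0\}$, and let $\lambda=d_0^A/2$. For $d>d_0$ and $|\sigma|\leq\lambda$, the series $w$ converges absolutely and is bounded. The same is true of its derivatives of order at most $3$ in $t,\theta$ and $K$, because of the weight $k^{10}$ and the choice of $s$. Derivatives in $y$ are bounded near $Q$ by Cauchy's estimates. As $\varphi\geq0$ for $t\geq0$, formula \eqref{subst} defines a solution for large $t$. It is $\bG$-invariant, real for real $y$, and satisfies the required bounds.
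\end{proof}

\end{document}
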